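\documentclass{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\sgn}{sgn}

\title{Blowup and wave breaking in surface wave models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that singularities form in the nonlocal Burgers equations which govern weakly nonlinear Rayleigh waves and waves on current-vortex sheets. For current-vortex sheets, and for an explicit open class of elastic materials, every nontrivial smooth profile, periodic or integrable, blows up in finite time. For every real kernel with nonzero advection coefficient, some classical solutions remain bounded while their derivatives become unbounded.
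\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A sound wave of finite amplitude steepens and breaks, and the inviscid Burgers equation explains why. A Rayleigh wave on a solid, or a wave on a current-vortex sheet in a plasma, is just as free of dispersion, and one expects it to meet the same fate. Shock fronts are indeed seen in laser-generated Rayleigh waves \cite{Lom}.

But each harmonic of a surface wave penetrates the medium to its own depth, and this makes the nonlinearity nonlocal. The profile obeys a {\em nonlocal Burgers equation}:
\begin{equation}\label{E:main}
\partial_tu+\frac12\partial_xB(u,u)=0,\qquad
B(u,v)=\iint b(j,k)\widehat u(j)\widehat v(k)e^{i(j+k)x}~dj\,dk,
\end{equation}
where
\begin{equation}\label{def:b}
b(j,k)=\frac{|j+k|}{k_{\max}}\,g\Big(\frac{k_{\min}}{k_{\max}}\Big).
\end{equation}
Here $t$ is a slow time, $x$ is the position in the frame of the linear wave, and $u$ is real valued; $k_{\max}$ and $k_{\min}$ are the largest and the smallest of $|j|$, $|k|$, $|j+k|$. We write $u=\int\widehat u(k)e^{ikx}dk$. Either $x\in\R$, or $x\in\T=\R/2\pi\mathbb Z$, in which case $u$ has mean zero and integrals in frequency mean sums. The medium enters through a smooth function $g:[0,1]\to\R$ with $g(\theta)=g(1-\theta)$. The coefficient $g(0)$ measures the advection of short waves by long ones. We assume that it is not zero and, multiplying $u$ by a constant, that
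\[
g(0)=1.
\]

For Rayleigh waves, \eqref{E:main} goes back to Lardner \cite{Lardner}, Parker \cite{Parker} and Zabolotskaya \cite{Zab}, and Coulombel and Williams \cite{CW} justified it for short times. Hunter \cite{Hunter89} derived equations of this kind for general hyperbolic boundary value problems; see also \cite{AHP, BGC, AuH}.

The best known case is $g\equiv1$. Let $\cH$ be the Hilbert transform, with the symbol $-i\sgn(k)$, let $\Lambda=\cH\partial_x$, and write
\[
u=-2\Lambda\varphi,
\]
where $\varphi$ has mean zero in the periodic setting. Then $\varphi$ is proportional to the displacement of the surface, and for $g\equiv1$, \eqref{E:main} reads
\begin{equation}\label{E:HIZ}
\partial_t\varphi+\frac12\cH\partial_x^2\big((\cH\varphi)^2\big)+(\cH\varphi)\partial_x^2\varphi=0.
\end{equation}
Hamilton, Il'insky and Zabolotskaya \cite{HIZ} proposed it as a model for Rayleigh waves. Al\`\i\ and Hunter \cite{AH} found that it is exactly the amplitude equation for current-vortex sheets in incompressible magnetohydrodynamics, and Secchi \cite{Secchi} met it again on a plasma-vacuum interface.

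Smooth solutions exist for a short time \cite{Hunter06, BG}, and computations have long indicated that they then become singular; see \cite{Parker, Zab, AH}, for instance. To the best of our knowledge, this has not been proved for \eqref{E:HIZ} or for any elastic material.

Much more is known about {\em linear} nonlocal perturbations of the Burgers equation. Seliger \cite{Seliger} and Constantin and Escher \cite{CE} treated regular kernels by means of a Riccati equation for the slope. Hur \cite{Hur} proved breaking for the Whitham equation, and Hur and Tao \cite{HT} for a bidirectional model. They follow the solution along the characteristics and cut the nonlocal term at a scale that varies with the solution, so as to compare it with the square of the slope. Oh and Pasqualotto \cite{OP} reached all orders of dispersion below one; see \cite{SW, BNR} for recent contributions. In these works the nonlocal term is weaker than the Burgers nonlinearity at small scales. In \eqref{E:main} the difference $u^2-B(u,u)$ has the same degree and the same scaling as $u^2$, and steepening the data does not make it negligible.

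We show that differential inequalities along the characteristics nevertheless settle the question. Let
\[
X^s=\{u=-2\Lambda\varphi:\varphi\in H^{s+1}\},\qquad s>3/2.
\]
Each $u_0=-2\Lambda\varphi_0\in X^s$ launches a unique classical solution. Its maximal time of existence $T$ does not depend on $s$, and if $T<\infty$ then no $H^s$ norm with $s>3/2$ stays bounded; see Theorem~\ref{T:exist}.

\begin{theorem}[Blowup in \eqref{E:HIZ}]\label{thm:HIZ}
Let $g\equiv1$. For every nonzero $\varphi_0\in H^{s+1}$, $s>3/2$, on $\R$ or $\T$,
\begin{equation}\label{E:T}
T\leq\frac{14\|\Lambda^{1/2}\varphi_0\|_{L^2}}{(\sup\varphi_0')^2}<\infty.
\end{equation}
\end{theorem}

For a general kernel, let
\begin{equation}\label{def:Gamma}
\Gamma^\pm(\omega)=(1+\omega^2)\int_0^1\Big((1-r)(g(r)-1)\pm\Big(g\Big(\frac r{1+r}\Big)-1\Big)\Big)\cos(\omega\log r)\frac{dr}r,
\end{equation}
and let $\gamma$ be the supremum of $\Gamma^\pm(\omega)$ over $\omega\in\R$ and both signs.

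\begin{theorem}[Blowup in \eqref{E:main}-\eqref{def:b}]\label{thm:all}
Assume that $\gamma<1$. Then $T<\infty$ for every nonzero $\varphi_0\in H^{s+1}\cap L^1$, $s>3/2$, on $\R$ or $\T$. On $\T$, moreover,
\begin{equation}\label{E:T'}
T\leq\frac2{(1-\gamma)(-\min\cH\varphi_0)}.
\end{equation}
The assumption holds if $g(\theta)=1+\sum_{n\geq1}g_n\theta^n(1-\theta)^n$ and
\begin{equation}\label{A:g}
\max\Big(\frac56g_1,-\frac9{20}g_1\Big)+\frac14\sum_{n\geq2}|g_n|<1.
\end{equation}
\end{theorem}

\begin{corollary}[Rayleigh waves]\label{cor}
For an isotropic hyperelastic solid with the Lam\'e constants $\lambda,\mu$, where $\mu>0$, $\lambda+\mu>0$, and the Murnaghan constants $\ell,m$, the condition $\gamma<1$ is open. It holds in each of the following cases:
\begin{itemize}
\item[(i)] $\lambda,\mu,m$ are arbitrary and $|\ell|$ is sufficiently large;
\item[(ii)] $\lambda=\mu$ and $\ell,m\geq0$;
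\item[(iii)] $\lambda=\mu$, $m\leq-3\mu$ and $\ell+4m+27\mu\leq0$.
\end{itemize}
\end{corollary}

Case (ii) contains a Saint Venant-Kirchhoff material ($\ell=m=0$), and (iii) concerns large negative third order constants, which are usual for metals.

The data in these results need not be symmetric, large or steep. Some restriction on the kernel is unavoidable for such a conclusion, because $\cos x$ is a stationary solution when $g(1/2)=0$. But no kernel escapes singularities altogether.

\begin{theorem}[Wave breaking for every kernel]\label{thm:break}
For any $g$ as above and for $\epsilon>0$ sufficiently small, there is an odd $u_0\in X^{(3+\epsilon)/2}$ on $\R$ such that $T<\infty$,
\[
\sup_{0\leq t<T}\|u(t)\|_{H^1(\R)}<\infty\qquad\text{and}\qquad
\Big|\frac54(T-t)\partial_xu(0,t)+1\Big|\leq C\epsilon
\]
for all $t\in[0,T)$, where $C$ depends only on $g$. In particular, $u$ stays bounded whereas $\partial_xu(0,t)\to-\infty$.
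\end{theorem}

The proofs of Theorems~\ref{thm:HIZ} and \ref{thm:all} keep the two steps of \cite{HT}: an ordinary differential equation along a characteristic, and a cut of the nonlocal term at a variable scale. The new point is that if one follows $\cH u$ or $\partial_x^{-1}u$, rather than $\partial_xu$, then the whole forcing is a positive quadratic form. The cut now bounds it from {\em below}. Castro, C\'ordoba and Gancedo \cite{CCG} followed $\cH u$ along the characteristics of the Burgers-Hilbert equation, and Bauer, Kolev and Preston \cite{BKP} used a positive commutator in a vorticity model. Testing positivity by the Mellin transform is an idea of C\'ordoba, C\'ordoba and Fontelos \cite{CCF}.

In Theorem~\ref{thm:break} we arrive, as in \cite{HT}, at a Riccati equation whose nonlocal error is a small multiple of the square of the slope. The smallness comes from spreading the slope over many scales, a device due to Elgindi and Jeong \cite{EJ} and Elgindi \cite{Elgindi}. We maintain it by weighted estimates in rescaled variables, in the manner of \cite{Elgindi, CHH}.

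The theorems leave some questions open. The first two bound the lifespan but do not describe the singularity. The solutions in the third are only slightly better than $C^1$, and we do not know whether $C^\infty$ solutions blow up when $\gamma\geq1$. We do not treat the complex kernels of anisotropic crystals, and we make no claim of blowup for the free boundary problems from which \eqref{E:main} is derived.

\subsection*{Remarks on dispersion and dissipation}
On $\T$, add to \eqref{E:main} a real Fourier multiplier whose symbol satisfies $|\mathfrak m(k)|+k|\mathfrak m'(k)|\leq Ck^a$ for $k\geq1$, where $a<1$. The dispersion of the Whitham equation is an example. If $\gamma<1$ and $-\min\cH\varphi_0$ is sufficiently large, then there is still no global solution in $X^s$. We prove this in Section~\ref{sec:all}.

\section{Local well-posedness}\label{sec:existence}

For more regular data the following is in \cite{Hunter06, BG}. We need it down to $s>3/2$.

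\begin{theorem}[Local well-posedness]\label{T:exist}
For $u_0\in X^s$, $s>3/2$, there is a maximal solution $u\in C([0,T);X^s)$ of \eqref{E:main}, unique in $L^\infty_{\rm loc}([0,T);X^s)$. The quantity
\begin{equation}\label{def:E}
\cE^2=\int_0^\infty\frac{|\widehat u(k)|^2}k~dk=\frac1\pi\|\Lambda^{1/2}\varphi\|_{L^2}^2
\end{equation}
is conserved. If $T<\infty$ then $\int_0^T\|k\widehat u(t)\|_{L^1}dt=\infty$.
\end{theorem}

\begin{proof}
On the plane $k_1+k_2+k_3=0$, the function $\beta=g(k_{\min}/k_{\max})/k_{\max}$ is symmetric in its three arguments. Hence
\[
\frac d{dt}\int|k|^{2\sigma}|\widehat u|^2dk
=\frac i3\iint\Big(\sum_{n=1}^3k_n|k_n|^{2\sigma+1}\Big)\beta\,\widehat u(k_1)\widehat u(k_2)\widehat u(k_3)~dk_1dk_2.
\]
The middle one of the $|k_n|$ is $k_{\rm mid}=k_{\max}-k_{\min}\geq k_{\max}/2$, and the sum equals
\[
\pm\big(k_{\max}^{2\sigma+2}-k_{\rm mid}^{2\sigma+2}-k_{\min}^{2\sigma+2}\big).
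\]
It vanishes for $\sigma=-1/2$, so that $\cE$ is conserved. Its product with $\beta$ is bounded by $Ck_{\min}k_{\rm mid}^sk_{\max}^s$ for $\sigma=s$, and by $Ck_{\rm mid}k_{\min}^{-1}k_{\max}^{-1}$ for $\sigma=-1$. Young's inequality gives
\[
\Big|\frac d{dt}\|u\|_{X^s}^2\Big|\leq C\|k\widehat u\|_{L^1}\|u\|_{X^s}^2\leq C\|u\|_{X^s}^3,
\]
where $\|u\|_{X^s}^2=\int(|k|^{-2}+|k|^{2s})|\widehat u|^2dk$.

The difference $v$ of two solutions satisfies $\partial_tv+\frac12\partial_xB(u_1+u_2,v)=0$. We take $\sigma=-1/2$ and symmetrize in the two frequencies $k_2,k_3$ of $v$. The resulting multiplier is bounded by $|k_1\beta|\leq C|k_1||k_2k_3|^{-1/2}$, whence
\[
\Big|\frac d{dt}\|\Lambda^{-1/2}v\|_{L^2}^2\Big|\leq C\|k(\widehat u_1+\widehat u_2)\|_{L^1}\|\Lambda^{-1/2}v\|_{L^2}^2.
\]
This proves uniqueness. The projection of \eqref{E:main} onto $|k|\leq n$ is an ordinary differential equation in $X^s$, and it obeys the same bounds uniformly in $n$. Existence, continuity in time and the continuation criterion follow by the standard compactness argument and Gronwall's inequality.
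\end{proof}

Since $(1+|k|)\widehat u\in C([0,T);L^1)$ and $b$ is bounded, $u$, $\cH u$ and $\partial_x^{-1}u$ are $C^1$ in $(x,t)$, and the frequency integrals in the next two sections converge absolutely.

\section{Proof of Theorem~\ref{thm:HIZ}}\label{sec:HIZ}

Let $X(t)$ solve $dX/dt=u(X,t)$, where $X(0)$ is a point at which $\varphi_0'$ attains its maximum. The maximum is positive because $\varphi_0\neq0$. Let
\[
v(t)=\partial_x\varphi(X(t),t)=\frac12\cH u(X(t),t)\quad\text{and}\quad a(k)=\widehat u(k,t)e^{ikX(t)}.
\]
Applying $\cH$ to \eqref{E:main}, we find
\begin{equation}\label{e:v}
\frac{dv}{dt}=\frac12Q,\qquad Q=\Big(u\Lambda u-\frac12\Lambda B(u,u)\Big)(X(t),t).
\end{equation}

\begin{lemma}\label{lem:Q}
If $g\equiv1$ then $Q\geq|v|^3/(24\cE)$.
\end{lemma}

\begin{proof}
The symmetric symbol of $Q$ is $\frac12(|j|+|k|-|j+k|^2/k_{\max})$. It vanishes when $jk>0$. For $0<j\leq k$, twice its value at $(j,-k)$ is
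\[
j+k-\frac{(k-j)^2}k=3j-\frac{j^2}k=6\int_0^\infty\Big(1-\frac Nj\Big)_+\Big(1-\frac Nk\Big)_+dN,
\]
where $dN$ is the Lebesgue measure in the periodic setting as well. Since $a(-k)=\overline{a(k)}$,
\[
Q=6\int_0^\infty|Z(N)|^2dN,\qquad Z(N)=\int_0^\infty\Big(1-\frac Nk\Big)_+a(k)~dk.
\]
Observe that $\operatorname{Im}Z(0)=v$. In the combination $Z(0)-2Z(N)+Z(2N)$, the multiplier of $a(k)$ lies between $0$ and $1$ and vanishes for $k\geq2N$. Hence the Cauchy-Schwarz inequality and \eqref{def:E} give
\[
|Z(0)-2Z(N)+Z(2N)|\leq2N\cE.
\]
We cut at $\delta=|Z(0)|/(4\cE)$. For $N\leq\delta$ we have $|2Z(N)-Z(2N)|\geq\frac12|Z(0)|$, and therefore
\[
\frac{|Z(0)|^3}{16\cE}\leq\int_0^\delta|2Z(N)-Z(2N)|^2dN\leq9\int_0^\infty|Z(N)|^2dN=\frac32Q.\qedhere
\]
\end{proof}

By \eqref{e:v} and the lemma, $v$ increases and $d(v^{-2})/dt\leq-1/(24\cE)$ on $[0,T)$. Thus $T\leq24\cE/v(0)^2$. Since $24/\sqrt\pi<14$, this is \eqref{E:T}. \qed

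\section{Proof of Theorem~\ref{thm:all}}\label{sec:all}

Let $\psi=\partial_x^{-1}u=-2\cH\varphi$, so that $\partial_t\psi+\frac12B(u,u)=0$. We claim that $\psi_0$ is positive somewhere. On $\T$ it is nonzero and has mean zero. On $\R$, we have $\widehat\psi_0=2i\sgn(k)\widehat\varphi_0$, where $\widehat\varphi_0$ is bounded and continuous. Hence
\[
\int\psi_0(x)e^{-x^2/R^2}dx=\sqrt\pi\int\widehat\psi_0(k/R)e^{-k^2/4}dk\to0\qquad\text{as $R\to\infty$},
\]
and $\psi_0\leq0$ would force $\psi_0=0$ by monotone convergence.

We now move at half the characteristic speed. Let $dX/dt=\frac12u(X,t)$, where $X(0)$ is a maximum point of $\psi_0$. Let $v(t)=\psi(X(t),t)$ and $a(k)=\widehat u(k,t)e^{ikX(t)}$. Then $v(0)>0$ and
\begin{equation}\label{e:P}
\frac{dv}{dt}=P,\qquad P=\frac12\big(u^2-B(u,u)\big)(X(t),t).
\end{equation}
For $j,k>0$ let $r(j,k)=\min(j/k,k/j)$, and let
\[
P_0=\int_0^\infty\!\!\int_0^\infty r(j,k)a(j)\overline{a(k)}~dj\,dk.
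\]

\begin{lemma}\label{lem:P}
We have $P\geq(1-\gamma)P_0$ and, for any $N>0$,
\begin{equation}\label{I:cut}
|v|\leq\frac2NP_0^{1/2}+2\int_{0<k<N}|\widehat\psi(k,t)|~dk.
\end{equation}
\end{lemma}

\begin{proof}
For $j,k>0$, \eqref{def:b} says that $b(j,-k)=(1-r)g(r)$ and $b(j,k)=g(r/(1+r))$. Write $a=a_++ia_-$, where $a_\pm$ are real. Then
\begin{align*}
P&=\operatorname{Re}\iint_{j,k>0}\Big((1-b(j,-k))a(j)\overline{a(k)}+(1-b(j,k))a(j)a(k)\Big)dj\,dk\\
&=\sum_\pm\iint_{j,k>0}(r-K^\pm)a_\pm(j)a_\pm(k)~dj\,dk,
\end{align*}
where $K^\pm=(1-r)(g(r)-1)\pm(g(r/(1+r))-1)$.

We regard $r=e^{-|\rho|}$ and $K^\pm$ as even functions of $\rho=\log(j/k)$. Their integrals against $e^{-i\omega\rho}$ are $2/(1+\omega^2)$ and $2\Gamma^\pm(\omega)/(1+\omega^2)$. Since $g$ is symmetric and $g(0)=1$, the function $K^\pm$ belongs to $W^{2,1}(\R)$, and
\begin{equation}\label{I:Gamma}
|\Gamma^\pm(\omega)|\leq C\|g-1\|_{C^2}.
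\end{equation}
Let $\widetilde a(\omega)=\int_0^\infty k^{i\omega}a(k)dk$, and likewise for $a_\pm$. Fourier inversion gives
\begin{equation}\label{e:Mellin}
P=\frac1\pi\sum_\pm\int\frac{1-\Gamma^\pm}{1+\omega^2}|\widetilde a_\pm|^2d\omega,\qquad
P_0=\frac1\pi\sum_\pm\int\frac{|\widetilde a_\pm|^2}{1+\omega^2}d\omega=\frac1\pi\int\frac{|\widetilde a|^2}{1+\omega^2}d\omega.
\end{equation}
This proves the first assertion.

The same formula shows that $r$ defines a nonnegative Hermitian form on finite measures. The Cauchy-Schwarz inequality for this form, applied to $a(k)dk$ and the unit mass at $N$, yields $|\int_0^\infty r(k,N)a(k)dk|^2\leq P_0$. Since
\[
v=2\operatorname{Im}\int_0^\infty\frac{a(k)}k~dk\quad\text{and}\quad
\frac1k=\frac{r(k,N)}N+\frac1k\Big(1-\frac{k^2}{N^2}\Big)_+,
\]
\eqref{I:cut} follows.
\end{proof}

\subsection*{Blowup on $\T$}
We take $N=1$, so that the last term of \eqref{I:cut} is absent. Then $dv/dt\geq\frac14(1-\gamma)v^2$, and \eqref{E:T'} follows.

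A multiplier as in the remarks in Section~\ref{sec:intro} adds to \eqref{e:P} a term of size at most $2|\sum_{k\geq1}k^{-1}\mathfrak m(k)a(k)|$. We may write $k^{-1}\mathfrak m(k)=h(\log k)$ for $k\geq1$, where $h\in H^1(\R)$. By Fourier inversion and \eqref{e:Mellin}, the term is at most $CP_0^{1/2}$. Since $P_0\geq v^2/4$, we still have $dv/dt\geq\frac18(1-\gamma)v^2$ if $v(0)$ is sufficiently large.

\subsection*{Blowup on $\R$}
Since $k_{\max}\geq|jk|^{1/2}$ in \eqref{def:b}, the conservation of $\cE$ implies
\[
|\partial_t\widehat\psi(k,t)|\leq\|g\|_{L^\infty}\cE^2|k|.
\]
Hence the last term of \eqref{I:cut} does not exceed $2\int_0^N|\widehat\psi_0|dk+\|g\|_{L^\infty}\cE^2N^2t$. We let the cut move with time,
\[
N(t)=\delta(1+t)^{-1/2},
\]
and fix $\delta>0$ so small that this bound is below $\frac12v(0)$ for all $t\geq0$. Since $v(t)\geq v(0)$, it follows that $P_0\geq N^2v^2/16$ and
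\[
\frac{dv}{dt}\geq\frac{(1-\gamma)\delta^2}{16(1+t)}v^2.
\]
Therefore $\log(1+T)\leq16/((1-\gamma)\delta^2v(0))$.

\subsection*{Sufficiency of \eqref{A:g}}
The right side of \eqref{def:Gamma} is linear in $g-1$, and the series may be integrated term by term. The next lemma, proved in Appendix~\ref{sec:appendix}, thus shows that $\gamma$ is at most the left side of \eqref{A:g}. This finishes the proof of Theorem~\ref{thm:all}.

\begin{lemma}\label{lem:Gamma}
Let $\Gamma_n^\pm$ be \eqref{def:Gamma} for $g-1=\theta^n(1-\theta)^n$. Then $-\frac9{20}\leq\Gamma_1^\pm\leq\frac56$, and $|\Gamma_n^\pm|\leq\frac14$ for $n\geq2$.
\end{lemma}

\subsection*{Proof of Corollary~\ref{cor}}
Let $U$ be a plane displacement of the half space $y>0$, and let $\mathsf E=\frac12(\nabla U+\nabla U^T+\nabla U^T\nabla U)$. Up to terms of order four, the stored energy is
\[
\frac\lambda2(\operatorname{tr}\mathsf E)^2+\mu\operatorname{tr}\mathsf E^2+\frac{\ell+2m}3(\operatorname{tr}\mathsf E)^3-2m\operatorname{tr}\mathsf E\det\mathsf E.
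\]
Let $d=\partial_xU_1+\partial_yU_2$, $e_0=\partial_xU_2-\partial_yU_1$, $e_1=\partial_xU_1-\partial_yU_2$ and $e_2=\partial_yU_1+\partial_xU_2$. Four times the cubic part of the energy is
\begin{equation}\label{def:W3}
\kappa_1d^3+\kappa_2\,de_0^2+\kappa_3\,d(e_1^2+e_2^2),
\end{equation}
where
\[
\kappa_1=\lambda+\mu+\tfrac13(4\ell+2m),\qquad\kappa_2=\lambda+\mu,\qquad\kappa_3=\lambda+3\mu+2m.
\]
The decay rates $0<q<p<1$ of a linear Rayleigh wave satisfy $(\lambda+2\mu)(1-p^2)=\mu(1-q^2)$ and $(1+q^2)^2=4pq$. With $L_p=e^{ikx-p|k|y}$ and $L_q=e^{ikx-q|k|y}$, the mode of wave number $k$ has
\begin{align*}
d&=-(1-p^2)L_p,&e_0&=2i\sgn(k)\sqrt{p(p-q)}\,L_q,\\
e_1&=(1+q^2)L_q-(1+p^2)L_p,&e_2&=2ip\sgn(k)(L_q-L_p).
\end{align*}

The kernel $g(k_{\min}/k_{\max})/k_{\max}$ of the amplitude equation is, up to a constant factor, the symmetric trilinear form of \eqref{def:W3}, evaluated on three such modes with $k_1+k_2+k_3=0$ and integrated over $y>0$; see \cite{Zab, BGC, AuH}. We take the wave numbers $\theta$, $1-\theta$, $-1$, sum over the three positions of the factor $d$, and drop the common factor $-(1-p^2)$. The result is $g=G/G(0)$, where $G=\kappa_1G_1+\kappa_2G_2+\kappa_3G_3$,
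\begin{align*}
G_1={}&\frac{3(1-p^2)^2}{2p},\qquad G_2=4p(p-q)\Big(R_1-\frac1{p+q}\Big),\\
G_3={}&\frac{3(1+p^2)^2+4p^2}{2p}-\frac{12p^2-4pq}{p+q}+4p(p+q)R_1\\
&-2(1+p^2)(1+q^2)\Big(R_2+\frac1{p+q}\Big),
\end{align*}
and, with $z=\theta(1-\theta)$,
\[
R_1=\frac{p+3q}{2q(p+q)+(p-q)^2z},\qquad R_2=\frac{3p+q}{2p(p+q)+(p-q)^2z}.
\]
Here $R_1$ is the sum of $(2q+(p-q)k)^{-1}$ over $k=\theta,1-\theta$, and $R_2$ is that of $(2p-(p-q)k)^{-1}$.

By linearity and \eqref{I:Gamma}, $\gamma$ depends continuously on the elastic constants wherever $G(0)\neq0$. Moreover, $G-G(0)$ is independent of $\ell$, while $G(0)$ is a nonconstant affine function of $\ell$. Hence $\gamma\to0$ as $|\ell|\to\infty$, which proves (i). We also see that Theorem~\ref{thm:break} applies for all but one value of $\ell$.

Let $\lambda=\mu$. Then $q^2=2/\sqrt3-1$ and $p^2=(3+2\sqrt3)/9$, so that $G_1/p=0.1658\ldots$ and
\[
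\frac{G_2}p=2-2\sqrt3+\frac{10/\sqrt3-2}{1+\delta_1z},\qquad
\frac{G_3}p=2\sqrt3-6+\frac{8+4/\sqrt3}{1+\delta_1z}-\frac{10-2\sqrt3}{1+\delta_2z},
\]
where $\delta_1=1/(3+\sqrt3)$ and $\delta_2=1/(5+3\sqrt3)$. For a power series let
\[
\cM\Big(\sum c_nz^n\Big)=c_0-\max\Big(\frac56c_1,-\frac9{20}c_1\Big)-\frac14\sum_{n\geq2}|c_n|.
\]
Then \eqref{A:g} holds if $\cM(G)>0$ or $\cM(-G)>0$. On the cone where $(-1)^nc_n\geq0$ for all $n\geq1$, $\cM$ agrees with a linear functional. The cone contains $\pm G_1$, $G_2$ and $G_3-G_2$. Summing geometric series, we find
\[
\cM(G_1)/p=0.1658\ldots,\qquad\cM(G_2)/p=1.897\ldots,\qquad\cM(G_3)/p=0.417\ldots.
\]
In case (ii) all $\kappa_n$ are positive, and $\cM(G)>0$. In case (iii) we have $\kappa_3\leq-\kappa_2$, so that $-G$ is in the cone, and
\[
\cM(-G)=-\sum\kappa_n\cM(G_n)=-p\,(0.221\ldots)\big(\ell+(4.27\ldots)m+(26.2\ldots)\mu\big)>0.
\]
This proves the corollary. \qed

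\section{Proof of Theorem~\ref{thm:break}}\label{sec:break}

Throughout the section $C$ depends only on $g$. We seek a solution of the form
\begin{equation}\label{def:V}
u(x,t)=-\int_0^\infty k^{-2}V(\log k,t)\sin(kx)~dk.
\end{equation}
The origin is a characteristic, and the slope there is $\partial_xu(0,t)=-\int V(\rho,t)d\rho$. For $0<\epsilon\leq1$, let
\[
\cN_\epsilon(E,F)(\xi)=\epsilon\int_0^\infty E(\xi+\epsilon\log r)\,\cD_rF(\xi)\frac{dr}r,
\]
where
\[
\cD_rF(\xi)=\frac1{2r}\Big(\mathbf 1_{r<1/2}\frac{g(r)}{(1-r)^2}F(\xi+\epsilon\log(1-r))-\frac{g(\frac r{1+r})}{(1+r)^3}F(\xi+\epsilon\log(1+r))\Big).
\]
Then \eqref{E:main} becomes
\begin{equation}\label{e:V}
\partial_tV=\cN_1(V,V).
\end{equation}
The two terms of $\cD_r$ come from the pairs of frequencies $(rk,(1-r)k)$ and $(-rk,(1+r)k)$.

We first collect the estimates on $\cN_\epsilon$. Let $JE(\xi)=\int_{-\infty}^\xi E$, and let
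\[
S_0=\frac1{1+e^{-\xi}},\qquad F_0=S_0'=S_0(1-S_0),\qquad w=\frac{e^{\xi/2}}{F_0}.
\]
Then
\begin{equation}\label{e:F0}
F_0-F_0'=2S_0F_0\qquad\text{and}\qquad w'/w=2S_0-\tfrac12.
\end{equation}
We write $\langle\cdot\,,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $L^2(w^2d\xi)$, and $\|f\|_1=\|f\|+\|f'\|$. The weight is comparable to $e^{-\xi/2}$ for $\xi<0$ and to $e^{3\xi/2}$ for $\xi>0$. Hence
\begin{equation}\label{I:Hardy}
\|f\|_{L^1}\leq C\|f\|,\qquad\|wf\|_{L^\infty}\leq C\|f\|_1,\qquad\|Jf\|\leq C\|f\|\quad\text{if $\textstyle\int f=0$}.
\end{equation}
For the last of these, integrate from $-\infty$ when $\xi<0$ and from $+\infty$ when $\xi>0$, and apply Young's inequality.

\begin{lemma}\label{lem:approx}
We have
\begin{align}
\|\cN_\epsilon(E,f)-\tfrac52f\,JE\|&\leq C\epsilon(\|E\|_{L^1}+\|E\|_{L^2})\|f\|_1,\label{I:N1}\\
\|\cN_\epsilon(E,F_0)-(\tfrac52F_0-\epsilon F_0')JE\|_1&\leq C\epsilon\|e^{\xi/2}E\|_{H^1}.\label{I:N2}
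\end{align}
\end{lemma}

\begin{lemma}\label{lem:energy}
Let $W>0$ and $\epsilon|W'|\leq\kappa W$, where $\kappa\leq3$. If $E\in L^1\cap H^1$ and $W\phi\in H^1$ then
\[
\Big|\int\cN_\epsilon(E,\phi)\phi W^2d\xi\Big|\leq\int\big((\tfrac52+\kappa)J|E|+C\epsilon E^*\big)\phi^2W^2d\xi,
\]
where $E^*(\xi)=\sup_{\xi'}e^{-(\xi'-\xi)_+/2}|E(\xi')|$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:appendix}.

\subsection*{The rescaled equation}
Let
\begin{equation}\label{def:F}
V(\rho,t)=\frac45\epsilon A\,F(\epsilon\rho-\zeta,\tau),\qquad
\frac{d\tau}{dt}=A,\quad\frac{dA}{d\tau}=\alpha A,\quad\frac{d\zeta}{d\tau}=c,
\end{equation}
where $\tau=\zeta=0$ and $A=1$ at $t=0$. Then \eqref{e:V} is equivalent to
\[
\partial_\tau F=cF'-\alpha F+\tfrac45\cN_\epsilon(F,F).
\]
We choose
\[
\alpha=\frac45\int\cN_\epsilon(F,F)~d\xi\qquad\text{and}\qquad c=2-\alpha+\frac45\epsilon.
\]
The former choice preserves $\int F=1$. We write $F=F_0+f$, where $\int f=0$, and we let $\sigma=Jf$ and $S=S_0+\sigma$. By \eqref{e:F0},
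\begin{equation}\label{e:f}
\partial_\tau f=cf'-\alpha f+\tfrac45\cN_\epsilon(F,f)+2F_0\sigma+R,
\end{equation}
where
\[
R=2(1-\alpha)(1-S_0)F_0+\tfrac45\epsilon(1-S)F_0'+\tfrac45\big(\cN_\epsilon(F,F_0)-(\tfrac52F_0-\epsilon F_0')S\big).
\]

\begin{lemma}\label{lem:f}
Let $\epsilon$ be sufficiently small, $\int f_0=0$ and $\|f_0\|_1\leq\epsilon$. Then \eqref{e:f} has a solution for all $\tau\geq0$, with $f(0)=f_0$, such that $\|\partial_\tau f\|$ is bounded and
\begin{equation}\label{claim:f}
\|f\|_1+|\alpha-1|+|c-1|\leq C\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
We add $\nu f''$ to the right side of \eqref{e:f}, where $0<\nu\leq\epsilon$. By Lemma~\ref{lem:approx} and \eqref{I:Hardy}, the right side of \eqref{e:f} is a bounded polynomial map between the spaces of mean zero functions with the norms $\|\cdot\|_1$ and $\|\cdot\|$. A contraction argument with the heat semigroup gives a local solution, with $\|f''\|$ square integrable in time. It continues as long as $\|f\|_1$ is bounded.

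Suppose that $\|f\|_1\leq1$. Since $\int2SF=1$, Lemma~\ref{lem:approx} and \eqref{I:Hardy} show that
\begin{equation}\label{I:R}
|\alpha-1|+|c-1|+\|R\|_1\leq C\epsilon.
\end{equation}
Here we used that $wF_0=e^{\xi/2}\leq w$ and $e^{\xi/2}(1-S_0)\in H^1$. Let $\cL\phi=\phi'-\phi+2S_0\phi$. By \eqref{e:F0} and integration by parts,
\[
\langle\cL\phi,\phi\rangle=-\tfrac12\|\phi\|^2\qquad\text{and}\qquad\langle\phi'',\phi\rangle\leq C\|\phi\|^2.
\]
By \eqref{I:N1} and \eqref{I:R},
\[
\partial_\tau f=\nu f''+\cL f+2F_0\sigma+R_0,\qquad\|R_0\|\leq C(\epsilon+\|f\|_1^2).
\]
Since $\cL f+2F_0\sigma=(\cL\sigma)'$, the function $R_0$ has mean zero and
\[
\partial_\tau\sigma=\nu\sigma''+\cL\sigma+JR_0.
\]
Next we differentiate \eqref{e:f}, and apply \eqref{I:N1} to $\cN_\epsilon(F',f)$. This gives
\[
\partial_\tau f'=\nu f'''+cf''-\alpha f'+\tfrac45\cN_\epsilon(F,f')+4F_0f+2F_0'\sigma+\widetilde R,
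\]
where $\|\widetilde R\|\leq C(\epsilon+\|f\|_1^2)$. Lemma~\ref{lem:energy}, with $W=w$ and $\kappa=\frac32\epsilon$, yields
\[
\tfrac45\langle\cN_\epsilon(F,f'),f'\rangle\leq\langle2S_0f',f'\rangle+C(\epsilon+\|f\|_1)\|f'\|^2.
\]
Let $\mathcal R=C(\epsilon+\|f\|_1^2)\|f\|_1$. Since $|F_0'|\leq F_0\leq1/4$, we have shown that
\begin{align*}
\frac d{d\tau}\|\sigma\|^2&\leq-\|\sigma\|^2+\mathcal R,\\
\frac d{d\tau}\|f\|^2&\leq-\|f\|^2+\|\sigma\|\|f\|+\mathcal R,\\
\frac d{d\tau}\|f'\|^2&\leq-\|f'\|^2+(\|\sigma\|+2\|f\|)\|f'\|+\mathcal R.
\end{align*}
For a large absolute constant $K$, the quantity $Y=\|f'\|^2+K\|f\|^2+K^2\|\sigma\|^2$ is equivalent to $\|f\|_1^2$ and satisfies
\[
\frac{dY}{d\tau}\leq-\frac12Y+C(\epsilon+Y)Y^{1/2}.
\]
Hence $Y\leq C\epsilon^2$ for $\epsilon$ small. The solution is therefore global and obeys \eqref{claim:f}, uniformly in $\nu$.

It remains to let $\nu\to0$. By the Arzel\`a-Ascoli theorem and \eqref{I:Hardy}, a sequence of these solutions converges, for each $\tau$, strongly in $L^1\cap L^2$ and weakly for the norm $\|\cdot\|_1$. By \eqref{I:N1}, that suffices to pass to the limit in $\cN_\epsilon(F,f)$. The term $\cN_\epsilon(F,F_0)$ is affine in $f$, and so $\alpha$, $c$ and $R$ pass to the limit as well. The bound on $\partial_\tau f$ is read from \eqref{e:f}.
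\end{proof}

\subsection*{Blowup of the slope}
Since $wF_0=e^{\xi/2}$, we may cut $F_0$ off far to the left and restore its integral by a small bump. This produces $f_0$ as in Lemma~\ref{lem:f} such that $F_0+f_0$ vanishes near $-\infty$. We define $V$ by \eqref{def:F}. By \eqref{claim:f},
\[
e^{\tau/2}\leq A\leq e^{2\tau},\qquad\zeta\geq\tau/2,
\]
and $V$ solves \eqref{e:V} for $0\leq t<T_*$, where $T_*=\int_0^\infty A^{-1}d\tau<\infty$. Moreover, $|F|\leq C\min(e^{\xi/2},e^{-\xi})$. With $\xi=\epsilon\rho-\zeta$, therefore,
\begin{equation}\label{I:V}
|V|\leq CAe^{-\xi}\qquad\text{and}\qquad J|V|+V^*\leq CA\min(1,e^{\xi/2}).
\end{equation}
Let $I_a=\int e^{-2a\rho}V^2d\rho$ for $0<a\leq3$; it is finite at $t=0$. We apply Lemma~\ref{lem:energy} to $\cN_1(V,V)$, with the bounded weights $\min(e^{-a\rho},n)$. By Gronwall's inequality and monotone convergence, $I_a$ is locally bounded on $[0,T_*)$ and, in the integrated sense,
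\begin{equation}\label{I:I}
\frac{dI_a}{d\tau}\leq C\int\min(1,e^{\xi/2})e^{-2a\rho}V^2d\rho.
\end{equation}

Now $I_{5/2}$ is a constant multiple of $\|\Lambda^{-1}u\|_{L^2}^2$, and the first bound in \eqref{I:V} controls the high frequencies. Thus \eqref{def:V} defines a solution of \eqref{E:main} in $L^\infty_{\rm loc}([0,T_*);X^s)$ for $s=(3+\epsilon)/2$. It is the solution of Theorem~\ref{T:exist}, by uniqueness. Its slope $v(t)=\partial_xu(0,t)=-\frac45A$ obeys the Riccati equation
\[
\frac{dv}{dt}=-\frac54\alpha v^2,\qquad|\alpha-1|\leq C\epsilon,
\]
and tends to $-\infty$ as $t\to T_*$. Hence $T=T_*$, and an integration from $t$ to $T$ gives the asserted rate.

\subsection*{Boundedness of the solution}
The quantity $I_{1/2}$ is a constant multiple of $\|\partial_xu\|_{L^2}^2$. We cut the integral in \eqref{I:I} at $\rho=\zeta/(2\epsilon)$. To the left $\xi\leq-\zeta/2$, and to the right we use $|V|\leq CA$. Then
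\[
\frac{dI_{1/2}}{d\tau}\leq Ce^{-\zeta/4}I_{1/2}+CA^2e^{-\zeta/(2\epsilon)}\leq Ce^{-\tau/8}I_{1/2}+Ce^{4\tau-\tau/(4\epsilon)}.
\]
So $I_{1/2}$ is bounded if $\epsilon<1/16$. Together with the conservation of $\cE$, this bounds $u$ in $H^1(\R)$ on $[0,T)$, and the theorem is proved. \qed

\appendix

\section{Proofs of technical lemmas}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:Gamma}]
Let $\eta=\omega^2$ and $\Pi_n=\prod_{j\geq n}(1+\eta/j^2)^{-1}$. Since $\sum_{j\geq n}j^{-2}\geq1/n$, we have $0<\Pi_n\leq n/(n+\eta)$. Euler's beta integral and the product formula for the gamma function give $\Gamma_n^\pm=\operatorname{Re}D_n\pm E_n$, where
\[
D_n=\frac{(1+\eta)(n+1)!}{\prod_{j=n}^{2n+1}(j+i\omega)},\qquad
E_n=\frac{(1+\eta)((n-1)!)^2}{2(2n-1)!}\Pi_n.
\]
For $n=1$,
\[
\Gamma_1^\pm=\frac{12(1-\eta)\pm18\Pi_4}{(4+\eta)(9+\eta)}\leq\frac56.
\]
In view of $\Pi_4\leq4/(4+\eta)$, the lower bound $-9/20$ follows from
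\[
9(4+\eta)^2(9+\eta)+240(1-\eta)(4+\eta)-1440=3\big((\eta-6)^2(3\eta+7)+20\big)>0.
\]
For $n=2$, we use $|j+i\omega||j'+i\omega|\geq jj'+\eta$ and $\Pi_2=4\Pi_3/(4+\eta)$ to obtain
\[
|D_2|\leq\frac{6(1+\eta)}{(6+\eta)(20+\eta)}\leq\frac17,\qquad
E_2\leq\frac{1+\eta}{(4+\eta)(3+\eta)}\leq\frac3{28}.
\]
The two bounds add up to $1/4$. Finally, $|D_{n+1}/D_n|\leq(n+2)/(2n+3)<1$, and $E_n\leq\binom{2n}n^{-1}\leq1/20$ for $n\geq3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
We have $JE(\xi)=\epsilon\int_0^1E(\xi+\epsilon\log r)\,dr/r$. For $r<1/2$, the two coefficients in $\cD_r$ are
\[
1+(g'(0)+2)r+O(r^2)\quad\text{and}\quad1+(g'(0)-3)r+O(r^2).
\]
Consequently,
\[
|\cD_rf-\tfrac52f|\leq C(r|f|+\epsilon Mf')\qquad\text{for $r<1/2$},
\]
where $M$ is the Hardy-Littlewood maximal operator over intervals of radius at most $1$. It is bounded for the norm $\|\cdot\|$, because $w'/w$ is bounded. For $r\geq1/2$ the coefficient in $\cD_r$ is $O(r^{-4})$, and $w(\xi)\leq(1+r)^{1/2}w(\xi+\epsilon\log(1+r))$. By \eqref{I:Hardy}, then,
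\[
w\,|\cD_rf-\tfrac52f\,\mathbf 1_{r<1}|\leq C\min(r,r^{-2})\|f\|_1+C\epsilon\,\mathbf 1_{r<1/2}\,wMf'.
\]
By Minkowski's inequality, the first term contributes at most $C\epsilon\|E\|_{L^2}\|f\|_1$ to the left side of \eqref{I:N1}. The second contributes at most $C\epsilon\|E\|_{L^1}\|f'\|$.

For \eqref{I:N2}, we use that $|F_0^{(n)}|\leq CF_0$ for $n\leq3$ and $F_0(\xi+h)\leq e^{|h|}F_0(\xi)$. Taylor's formula shows that
\[
\cD_rF_0-(\tfrac52F_0-\epsilon F_0')\mathbf 1_{r<1}
\]
and its $\xi$-derivative are bounded by $C\min(r,r^{-2})F_0$. Now $wF_0=e^{\xi/2}$, and translating $E$ by $\epsilon\log r$ multiplies $\|e^{\xi/2}E\|_{H^1}$ by $r^{-\epsilon/2}$. Minkowski's inequality gives \eqref{I:N2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Let $\Phi=W\phi$ and $\theta=1-e^{-h}$. In the first term of $\cD_r$ we substitute $r=\theta$. In the second we substitute $r=e^h-1$ and replace $\xi$ by $\xi-\epsilon h$. The integral to be estimated becomes
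\begin{equation}\label{e:sym}
\epsilon\int\!\!\int_0^\infty\chi(\xi,h)E(\xi+\epsilon\log\theta)\Phi(\xi)\Phi(\xi-\epsilon h)~dh\,d\xi,
\end{equation}
where
\[
\chi=\frac{g(\theta)}{2\theta^2}\Big(\mathbf 1_{h<\log2}\,e^h\frac{W(\xi)}{W(\xi-\epsilon h)}-e^{-4h}\frac{W(\xi-\epsilon h)}{W(\xi)}\Big).
\]
To justify this, restrict first to $r>r_0$. The two lower limits for $h$ then differ by $O(r_0^2)$, and $\theta^{-2}=O(r_0^{-2})$ between them. The discrepancy tends to zero with $r_0$, because $E$ is bounded and vanishes at $-\infty$.

The quotients of $W$ lie between $e^{-\kappa h}$ and $e^{\kappa h}$. Hence $|\chi|\leq\overline\chi(h)$, where
\[
\overline\chi(h)=(\tfrac52+\kappa)h^{-1}\mathbf 1_{h<\log2}+Ce^{-h}.
\]
In \eqref{e:sym} we use $2|\Phi(\xi)\Phi(\xi-\epsilon h)|\leq\Phi^2(\xi)+\Phi^2(\xi-\epsilon h)$, and translate back in the second term. The coefficient of $\Phi^2(\xi)$ is then the average of
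\[
\epsilon\int_0^\infty\overline\chi(h)|E(\xi+\epsilon\log r)|~dh
\]
over the two choices $r=1-e^{-h}$ and $r=e^h-1$. For either choice, $r<1$ and $dh/h=dr/r+O(1)dh$ when $h<\log2$, and $|E(\xi+\epsilon\log r)|\leq e^{h/2}E^*(\xi)$ for all $h$. The coefficient is therefore at most $(\frac52+\kappa)J|E|+C\epsilon E^*$.
\end{proof}

\begin{thebibliography}{LMH99}

\bibitem[AH03]{AH}
G.~Al\`\i\ and J.~K. Hunter, \emph{Nonlinear surface waves on a tangential discontinuity in magnetohydrodynamics}, Quart. Appl. Math. \textbf{61} (2003), 451--474.

\bibitem[AH13]{AuH}
L.~Austria and J.~K. Hunter, \emph{Nonlinear variational surface waves}, Commun. Inf. Syst. \textbf{13} (2013), 3--43.

\bibitem[AHP02]{AHP}
G.~Al\`\i, J.~K. Hunter, and D.~F. Parker, \emph{Hamiltonian equations for scale-invariant waves}, Stud. Appl. Math. \textbf{108} (2002), 305--321.

\bibitem[BG09]{BG}
S.~Benzoni-Gavage, \emph{Local well-posedness of nonlocal Burgers equations}, Differential Integral Equations \textbf{22} (2009), 303--320.

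\bibitem[BGC12]{BGC}
S.~Benzoni-Gavage and J.-F. Coulombel, \emph{On the amplitude equations for weakly nonlinear surface waves}, Arch. Ration. Mech. Anal. \textbf{205} (2012), 871--925.

\bibitem[BKP16]{BKP}
M.~Bauer, B.~Kolev, and S.~C. Preston, \emph{Geometric investigations of a vorticity model equation}, J. Differential Equations \textbf{260} (2016), 478--516.

\bibitem[BNR26]{BNR}
E.~Botelho, K.~T. Nguyen, and M.~Roy, \emph{Wave breaking for perturbed Burgers equations}, arXiv:2605.17134 (2026).

\bibitem[CCF05]{CCF}
A.~C\'ordoba, D.~C\'ordoba, and M.~A. Fontelos, \emph{Formation of singularities for a transport equation with nonlocal velocity}, Ann. of Math. \textbf{162} (2005), 1377--1389.

\bibitem[CCG10]{CCG}
A.~Castro, D.~C\'ordoba, and F.~Gancedo, \emph{Singularity formations for a surface wave model}, Nonlinearity \textbf{23} (2010), 2835--2847.

\bibitem[CE98]{CE}
A.~Constantin and J.~Escher, \emph{Wave breaking for nonlinear nonlocal shallow water equations}, Acta Math. \textbf{181} (1998), 229--243.

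\bibitem[CHH21]{CHH}
J.~Chen, T.~Y. Hou, and D.~Huang, \emph{On the finite time blowup of the De Gregorio model for the 3D Euler equations}, Comm. Pure Appl. Math. \textbf{74} (2021), 1282--1350.

\bibitem[CW20]{CW}
J.-F. Coulombel and M.~Williams, \emph{Geometric optics for surface waves in nonlinear elasticity}, Mem. Amer. Math. Soc. \textbf{263} (2020).

\bibitem[EJ20]{EJ}
T.~M. Elgindi and I.-J. Jeong, \emph{On the effects of advection and vortex stretching}, Arch. Ration. Mech. Anal. \textbf{235} (2020), 1763--1817.

\bibitem[Elg21]{Elgindi}
T.~M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. \textbf{194} (2021), 647--727.

\bibitem[HIZ95]{HIZ}
M.~F. Hamilton, Yu.~A. Il'insky, and E.~A. Zabolotskaya, \emph{Evolution equations for nonlinear Rayleigh waves}, J. Acoust. Soc. Amer. \textbf{97} (1995), 891--897.

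\bibitem[HT18]{HT}
V.~M. Hur and L.~Tao, \emph{Wave breaking in a shallow water model}, SIAM J. Math. Anal. \textbf{50} (2018), 354--380.

\bibitem[Hun89]{Hunter89}
J.~K. Hunter, \emph{Nonlinear surface waves}, Contemp. Math. \textbf{100} (1989), 185--202.

\bibitem[Hun06]{Hunter06}
J.~K. Hunter, \emph{Short-time existence for scale-invariant Hamiltonian waves}, J. Hyperbolic Differ. Equ. \textbf{3} (2006), 247--267.

\bibitem[Hur17]{Hur}
V.~M. Hur, \emph{Wave breaking in the Whitham equation}, Adv. Math. \textbf{317} (2017), 410--437.

\bibitem[Lar83]{Lardner}
R.~W. Lardner, \emph{Nonlinear surface waves on an elastic solid}, Internat. J. Engrg. Sci. \textbf{21} (1983), 1331--1342.

\bibitem[LMH99]{Lom}
A.~Lomonosov, V.~G. Mikhalevich, P.~Hess, E.~Yu. Knight, M.~F. Hamilton, and E.~A. Zabolotskaya, \emph{Laser-generated nonlinear Rayleigh waves with shocks}, J. Acoust. Soc. Amer. \textbf{105} (1999), 2093--2096.

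\bibitem[OP24]{OP}
S.-J. Oh and F.~Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem[Par88]{Parker}
D.~F. Parker, \emph{Waveform evolution for nonlinear surface acoustic waves}, Internat. J. Engrg. Sci. \textbf{26} (1988), 59--75.

\bibitem[Sec15]{Secchi}
P.~Secchi, \emph{Nonlinear surface waves on the plasma-vacuum interface}, Quart. Appl. Math. \textbf{73} (2015), 711--737.

\bibitem[Sel68]{Seliger}
R.~L. Seliger, \emph{A note on the breaking of waves}, Proc. Roy. Soc. London Ser. A \textbf{303} (1968), 493--496.

\bibitem[SW26]{SW}
J.-C. Saut and Y.~Wang, \emph{Refined wave breaking for the generalized Fornberg-Whitham equation}, arXiv:2602.22924 (2026).

\bibitem[Zab92]{Zab}
E.~A. Zabolotskaya, \emph{Nonlinear propagation of plane and circular Rayleigh waves in isotropic solids}, J. Acoust. Soc. Amer. \textbf{91} (1992), 2569--2575.

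\end{thebibliography}

\end{document}
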